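\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pf}{\noindent{\bf Proof :} }
\newcommand{\fin}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Minimal submanifolds of finite total curvature with prescribed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We adapt the gluing method of Mazzeo and Pacard \cite{MP} to determine which closed manifolds arise by compactifying complete minimal submanifolds of $\R^m$ of finite total curvature. In dimension $3\le n<m$ they are exactly the closed $n$-manifolds which immerse in $\R^m$. In particular, every closed orientable $3$-manifold occurs in $\R^4$, and every finitely presented group is the fundamental group of such a hypersurface in $\R^5$. The proof attaches a large number of small catenoidal ends to an arbitrary immersion. It also gives a Runge theorem, and embedded examples with any compactification in $\R^{4n+8}$.
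\end{abstract}

\section{Introduction and statement of the results}

The subject of this paper is the topology of complete minimal submanifolds of Euclidean space with finite total curvature. We look for complete immersions $X:\Sigma\to\R^m$ of a connected $n$-manifold, $2\le n<m$, whose second fundamental form $A$ and mean curvature vector $H_X=\mbox{tr}\,A$ satisfy
\begin{equation}
H_X=0,\qquad \int_\Sigma |A|^n<\infty .
\label{eq:ftc}
\end{equation}
Set $q=m-n$. For the graph of a function $v$ from a domain of $\R^n$ to $\R^q$, the first condition is the elliptic system
\begin{equation}
\cM(v)\equiv\gamma^{ab}(\nabla v)\,\partial_a\partial_b v=0,\qquad
\gamma_{ab}=\delta_{ab}+\langle\partial_av,\partial_bv\rangle .
\label{eq:mss}
\end{equation}

Solutions of (\ref{eq:ftc}) have a simple structure at infinity. When $n=2$, $\Sigma$ is conformally a closed surface with finitely many punctures \cite{CO}. When $n\ge3$, Anderson \cite{An} (see also \cite{Mo}) proved that $X$ is proper and has finitely many ends. Each end is the graph, over the complement of a ball in some $n$-plane, of a function whose gradient tends to zero. Adding a point to each end, with $x/|x|^2$ as coordinate, we obtain a closed manifold, the {\it compactification} of $\Sigma$. The problem is to decide which closed manifolds occur in this way.

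For surfaces the Weierstrass representation gives a very complete answer. Every closed Riemann surface occurs in $\R^3$ \cite{Pi}, and there is even a Runge theorem within this class \cite{Lo}, \cite{AL}. No such tool exists when $n\ge3$. A solution with one end is then a plane \cite{An}, and a hypersurface with two ends is a catenoid \cite{Sc}. Further examples have come from gluing. Fakhi and Pacard \cite{FP} constructed hypersurfaces with arbitrarily many ends, Coutant \cite{Co} and recently Aryan and McWeeney \cite{AM} constructed embedded ones, and Arezzo and Pacard \cite{AP} found examples in $\mathbb{C}^n$. All of these are assembled from planes joined by necks. As far as we know, the only compactifications obtained up to now are spheres and connected sums of $S^{n-1}$-bundles over the circle. Our main result is:

\begin{theorem}
Let $3\le n<m$. A closed connected $n$-manifold $M$ is the compactification of a complete minimal submanifold of $\R^m$ of finite total curvature if and only if $M$ immerses in $\R^m$. In that case, the number of ends may be taken to be any sufficiently large integer.
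\label{th:1}
\end{theorem}

Thus, by Whitney's immersion theorem, every closed connected $n$-manifold occurs in $\R^{2n-1}$. By Hirsch's theorem \cite{Hi}, the compactifications of two-sided hypersurfaces are exactly the stably parallelizable manifolds. For $n\ge4$ these have arbitrary finitely presented fundamental group, and the punctures do not change this group. For $n=3$ they are all the closed orientable $3$-manifolds. Chodosh and Li \cite{CL} proved that a complete two-sided minimal hypersurface in $\R^4$ has finite Morse index if and only if it has finite total curvature. So the theorem also identifies the compactifications of the finite index hypersurfaces of $\R^4$.

The existence part of Theorem~\ref{th:1} follows from a more precise statement.

\begin{theorem}
Let $f:M\to\R^m$ be a smooth immersion of a closed connected $n$-manifold, $2\le n<m$, and let $\omega\subset M$ be an open set containing the support of $H_f$. For every sufficiently large $k$ there are a set $P_k\subset\omega$ of $k$ points and a proper minimal immersion $X_k:M\setminus P_k\to\R^m$ of finite total curvature with compactification $M$. Each end is embedded and asymptotic to an end of a catenoid. As $k\to\infty$, $X_k$ converges to $f$, with all derivatives, uniformly on $M\setminus\omega$.
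\label{th:2}
\end{theorem}

\begin{corollary}
Let $X:\Sigma\to\R^m$ be a minimal immersion of a compact connected manifold with boundary, $2\le n<m$. Suppose that its normal bundle has a nowhere vanishing section over $\partial\Sigma$, as is the case for two-sided hypersurfaces and whenever $m\ge2n$. Then, on each compact subset of the interior of $\Sigma$, $X$ is a $C^\infty$ limit of restrictions of complete minimal immersions of finite total curvature.
\label{co:runge}
\end{corollary}

We use two ideas from the construction of singular Yamabe metrics in \cite{MP}. The first is that an end with a small neck is seen from outside as a multiple of a Green function, so that the necksizes are governed by a balancing condition. The second is that the position, axis and size of each end should be treated as nonlinear unknowns, chosen to match the outer solution to first order. What remains can then be solved for in a space with weight between $1$ and $2$, by integrating the two lowest eigenmodes from the far side of the end.

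In \cite{MP}, as in the constructions of minimal submanifolds cited above, the outer object is already close to a solution. Here it is an arbitrary immersion, and the number of ends tends to infinity. The balancing condition becomes a quadrature rule: the point sources created by the ends must converge weakly to $H_f$. Cancelling an error of unit size by a great many small gluings is an idea of Taubes \cite{Ta}, who used it for anti-self-dual metrics. Related limits appear in homogenization \cite{CM} and in Kapouleas' doublings \cite{Ka}. The proof stays short because we never invert the Jacobi operator of the glued manifold. We invert only two fixed operators, one on the catenoid and one on $M$, and couple them by Schauder's theorem.

The submanifolds of Theorem~\ref{th:2} generally intersect themselves, but this can be improved in two ways. Recall that a hypersurface is {\it Alexandrov embedded} if it is the boundary of a properly immersed $(n+1)$-manifold.

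\begin{theorem}
{\rm(a)} Suppose that $m=n+1$, that $f$ extends to an immersion of a compact manifold $W$ with boundary $M$, and that $H_f$ is nowhere zero and points into $W$. Then the $X_k$ may be chosen Alexandrov embedded. In particular, every closed connected orientable $3$-manifold is the compactification of an Alexandrov embedded solution of {\rm(\ref{eq:ftc})} in $\R^4$.

{\rm(b)} For $n\ge3$, every closed connected $n$-manifold is the compactification of a properly embedded solution of {\rm(\ref{eq:ftc})} in $\R^{4n+8}$.
\label{th:3}
\end{theorem}

We do not determine the least number of ends for a given $M$, nor which manifolds come from embedded hypersurfaces. The dimension $4n+8$ is presumably not optimal.

Sections 2 and 3 describe the catenoid and its linearized operator, and \S4 shows how to attach a catenoidal end to a small graph. The approximate solutions are defined in \S5 and their error is estimated in \S6. Theorems~\ref{th:1} and \ref{th:2} and the corollary are proved in \S7, and Theorem~\ref{th:3} in \S8. Throughout,
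\[
\al=\frac1{8n},\qquad c_n=|S^{n-1}| .
\]

\section{The catenoid}

Write $\R^m=\R^n\times\R^q$, let $r=|x|$ for $x\in\R^n$, and fix a unit vector $e\in\R^q$. The catenoid with axis $e$ is
\[
K=\{(x,\pm\psi(r)e):r\ge1\},\qquad \psi(r)=\int_1^r(\rho^{2n-2}-1)^{-1/2}\,d\rho .
\]
The two signs give its upper and lower halves. Let $s$ be arclength along the profile curve, positive on the upper half. The metric is $ds^2+r^2d\theta^2$, and
\[
\dot r^2=1-r^{2-2n},\qquad |A|^2=n(n-1)r^{-2n}.
\]
Since
\begin{equation}
\psi'(r)=r^{1-n}+O(r^{3-3n}),
\label{eq:psi}
\end{equation}
the lower half of $\tau K$ looks from a distance like a Green function with source $-c_n\tau^{n-1}e$.

We shall perturb $K$ vertically on its ends. Fix a smooth $O(n)$-invariant field of lines in $\R^n\times\R e$, transverse to $K$ and equal to $\R e$ where $r\ge2$. Adding the orthogonal complement of $e$ in $\R^q$ gives a bundle $\cZ$ of $q$-planes transverse to $K$. It is the vertical space $\R^q$ where $r\ge2$.

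Let $Y$ be an immersion of a domain of $K$ which is transverse to $\cZ$. We denote by $\cH(Y)$ the projection of $H_Y$ to $\cZ$ along the tangent plane of $Y$. Then $Y$ is minimal if and only if $\cH(Y)=0$. Where $r\ge2$ and $Y$ is the graph of $v$, we have $\cH(Y)=\cM(v)$.

Let $L$ be the linearization of $z\mapsto\cH(K+z)$ at $z=0$, acting on sections of $\cZ$. Orthogonal projection identifies $\cZ$ with the normal bundle and $L$ with the Jacobi operator. This is the direct sum of $\Delta_K+|A|^2$ and $q-1$ copies of $\Delta_K$.

\section{The linearized operator on the catenoid}

Let $\varpi$ be a smooth positive function of $s$ such that, for $r\ge2$,
\[
\varpi=r^{3/2}\ \mbox{ on the lower half},\qquad \varpi=r^{1/2-n}\ \mbox{ on the upper half}.
\]

\begin{definition}
For $p\in K$, let $|z|_{i,\al;p}$ be the $C^{i,\al}$ norm of $z$ on the ball of radius $1/4$ about $p$ for the metric of $K$ divided by $r(p)^2$. Set
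\[
\|z\|_{2}=\sup_p\varpi(p)^{-1}|z|_{2,\al;p},\qquad \|g\|_{0}=\sup_p r(p)^2\varpi(p)^{-1}|g|_{0,\al;p}.
\]
The spaces of sections of $\cZ$ for which these norms are finite are denoted $B_2$ and $B_0$.
\end{definition}

The next result is the analogue of the inversion on the punctured ball in \cite{MP}. Similar statements for the catenoid appear in \cite{FP}.

\begin{proposition}
$L:B_2\to B_0$ is an isomorphism.
\label{pr:lin}
\end{proposition}

\pf It suffices to solve the scalar equation $Pz=g$, where $P=\Delta_K+b$ and $b$ is either $|A|^2$ or $0$. On spherical harmonics of degree $\ell$, $P$ acts as
\[
P_\ell=\partial_s^2+(n-1)\frac{\dot r}{r}\,\partial_s-\frac{\ell(\ell+n-2)}{r^2}+b .
\]
On each end, $P_\ell$ has a regular singular point at $r=\infty$, with indicial roots $\ell$ and $2-n-\ell$. We treat low and high degrees separately. By the rescaled interior Schauder estimates, it is enough to bound the $L^2$ norm of $z(s,\cdot)$ on $S^{n-1}$ by $C\|g\|_0\,\varpi(s)$.

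\medskip
{\bf Step 1.} Let $\ell=0$ or $1$, so that both roots lie in $[1-n,1]$. The exponent $1/2-n$ is smaller than both. Hence variation of constants, with the integrals taken from $r=\infty$, gives a solution which is $O(\varpi)$ on the upper half, and there is only one such solution. Continue it to the lower half. The exponent $3/2$ is larger than both roots, so it is $O(\varpi)$ there as well.

\medskip
{\bf Step 2.} Now let $g$ and $z$ contain only degrees $\ell\ge2$. Horizontal translations give the Jacobi fields $r^{1-n}\theta_a$. Therefore $\zeta=r^{1-n}$ satisfies
\[
P_2\zeta\le-(n+1)r^{-2}\zeta
\]
for either choice of $b$. Both exponents of $\varpi$ lie strictly between the roots $-n$ and $2$ of $P_2$, so $P_2\varpi\le-c\,r^{-2}\varpi$ for $|s|\ge s_0$. For a large constant $C_*$, the function $\varpi+C_*\zeta$ then satisfies
\[
P_2(\varpi+C_*\zeta)\le-c'r^{-2}\varpi\quad\mbox{on all of }\R .
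\]
In particular $P_2$ obeys the maximum principle on bounded intervals, and $Pz=g$ has a unique solution on $|s|\le T$ with zero boundary values.

The function $y(s)=\|z(s,\cdot)\|_{L^2(S^{n-1})}$ satisfies $P_2y\ge-C\|g\|_0\,r^{-2}\varpi$ wherever it is positive. Thus $y\le C\|g\|_0(\varpi+C_*\zeta)$. This is the required bound for $s\le s_0$. For $s\ge s_0$ we compare $y$ once more, now with $\varpi$ itself. The constants do not depend on $T$, and we let $T\to\infty$.

For uniqueness, form the same supersolution with $3/2$ replaced by $7/4$ on the lower half. If $z\in B_2$ and $Pz=0$, the quotient of $y$ by this supersolution tends to zero at both ends. Hence $y=0$.
\fin

\section{Attaching an end to a graph}

Let $K_R$ be $K$ with the part $r>R$ of its lower half removed. Fix a radial cutoff function $\chi$ on $K$ which vanishes on the upper half and for $r\le3$, and equals $1$ on the lower half for $r\ge4$. Let $R\ge10$, and let $h$ be an $\R^q$-valued function on the ball $|x|\le2R$ with
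\begin{equation}
h(0)=0,\qquad \nabla h(0)=0,\qquad \sup|\nabla^2h|+R^\al[\nabla^2h]_\al\le\kappa .
\label{eq:h}
\end{equation}
Define an immersion of $K_{2R}$ by
\[
Y_0=K+\psi(R)e+\chi h .
\]
For $r\ge4$, its lower half is the graph of $h+w$, where $w=(\psi(R)-\psi(r))e$. The term $t$ in the next statement will be zero until \S8.

\begin{proposition}
There are constants $C_0,\kappa_0>0$, depending only on $n$ and $q$, with the following property. Suppose that {\rm(\ref{eq:h})} holds with $\kappa R\le\kappa_0$. Let $t\in B_0$ satisfy $\|t\|_0\le\kappa$ and vanish wherever $\chi=1$. Then there is $z\in B_2$, with $\|z\|_2\le C_0\kappa$, such that
\begin{equation}
\cH(Y_0+z)=\chi\cM(h)+t\quad\mbox{on }K_R.
\label{eq:loc}
\end{equation}
The choice of $z$ commutes with the orthogonal maps which preserve $\R^n$ and fix $e$. It depends continuously, in $C^2_{\rm loc}$, on $R$, on $h$ in $C^2$, and on $t$ in $C^0_{\rm loc}$, as long as the stated bounds hold.
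\label{pr:loc}
\end{proposition}

\pf Set $\cF(z)=\cH(Y_0+z)-\chi\cM(h)$ and $N(z)=\cF(z)-\cF(0)-Lz$. Let $\vartheta$ be a cutoff function at scale $R$, equal to $1$ on $K_R$ and supported in $K_{3R/2}$. We solve
\begin{equation}
z=L^{-1}\big(t-\vartheta\cF(0)-\vartheta N(z)\big),
\label{eq:locfix}
\end{equation}
which implies (\ref{eq:loc}).

The term $\cF(0)$ vanishes where $\chi=0$, and is $O(\kappa)$ for $3\le r\le4$. For $r\ge4$ on the lower half we use $\cM(w)=0$ to write
\[
\cF(0)=\big(\gamma^{ab}(\nabla w+\nabla h)-\gamma^{ab}(\nabla w)\big)\partial_a\partial_bw
+\big(\gamma^{ab}(\nabla w+\nabla h)-\gamma^{ab}(\nabla h)\big)\partial_a\partial_bh .
\]
Here $|\nabla h|\le\kappa r$, $|\nabla w|\le Cr^{1-n}$ and $|\nabla^2w|\le Cr^{-n}$. So both terms are $O(\kappa r^{1-n})$, and the same holds for their rescaled H\"older norms. As $r^{1-n}\le r^{-1/2}$, we get $\|\vartheta\cF(0)\|_0\le C\kappa$.

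Next let $\|z\|_2\le C_0\kappa$, and dilate the ball about a point $p\in K_{3R/2}$ by $1/r(p)$. The dilated pieces of $K$ have uniformly bounded geometry and are uniformly transverse to $\cZ$. Up to a translation, the dilated immersion $Y_0+z$ differs from $K$ by at most $C(1+C_0)\kappa R$ in $C^{2,\al}$. Since $\cH$ is a smooth quasilinear operator with linearization $L$ at $K$,
\[
\|\vartheta N(z)-\vartheta N(z')\|_0\le C(1+C_0)\kappa R\,\|z-z'\|_2
\]
for $z,z'$ in the ball of radius $C_0\kappa$. Choosing first $C_0$ large and then $\kappa_0$ small makes the right side of (\ref{eq:locfix}) a contraction of this ball.

Uniqueness of the fixed point gives the equivariance. If the data converge, a subsequence of the solutions converges in $C^2_{\rm loc}$ to an element of the same ball. Since $L$ is injective on $B_2$, the limit solves (\ref{eq:locfix}) for the limiting data. Continuity therefore follows from uniqueness too.
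\fin

We now join $Y_0+z$ to the graph of $h$. Fix a cutoff function $\eta(r/R)$, equal to $1$ for $r\le R/2$ and to $0$ for $r\ge3R/4$. Let $\hat Y$ be the submanifold which agrees with $Y_0+z$ on $K_{R/2}$, and with the graph of $h+\eta(w+z)$ over $R/2\le r\le2R$. Define
\begin{equation}
\sigma=\cM(h)-\cM\big(h+\eta(w+z)\big)\quad\mbox{for }4\le r\le 2R,
\label{eq:sigma}
\end{equation}
and $\sigma=0$ for $r\le4$. By (\ref{eq:loc}), $\sigma$ is supported in $R/2\le r\le3R/4$. The reason for this definition is the following immediate consequence of (\ref{eq:loc}) and (\ref{eq:sigma}):
\begin{equation}
\mbox{if }t=0\mbox{ and }\cM(h)=\sigma,\mbox{ then }\hat Y\mbox{ is minimal.}
\label{eq:key}
\end{equation}
Thus the end may be replaced by the source $\sigma$.

\begin{lemma}
The source satisfies
\[
\sup|\sigma|+R^\al[\sigma]_\al\le C(R^{-n}+\kappa R^{-1/2}),\qquad
\Big|\int\sigma\,dx+c_ne\Big|\le C(\kappa R^{n-1/2}+R^{2-2n}).
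\]
\label{le:sigma}
\end{lemma}

\pf Put $v=\eta(w+z)$. On the annulus $R/2\le r\le R$ we have
\[
|\nabla v|\le C(R^{1-n}+\kappa R^{1/2}),\qquad |\nabla^2v|\le C(R^{-n}+\kappa R^{-1/2}),
\]
and
\[
-\sigma=\Delta v+\big(\gamma^{ab}(\nabla h+\nabla v)-\delta^{ab}\big)\partial_a\partial_bv
+\big(\gamma^{ab}(\nabla h+\nabla v)-\gamma^{ab}(\nabla h)\big)\partial_a\partial_bh .
\]
Since $\gamma^{ab}(\xi)-\delta^{ab}=O(|\xi|^2)$ and $\kappa R\le\kappa_0$, it follows that
\[
\sigma=-\Delta(\eta w)+O(\kappa R^{-1/2}+R^{2-3n})
\]
in the rescaled $C^{0,\al}$ norm. This gives the first estimate. The second follows from (\ref{eq:psi}) and
\[
-\int_{r\ge R/2}\Delta(\eta w)\,dx=-c_n(R/2)^{n-1}\psi'(R/2)\,e .
\]
\fin

\section{Construction of the approximate solutions}

We turn to the immersion $f$ of Theorem~\ref{th:2}, and give $M$ the induced metric. Let $\cN$ be the normal bundle and $\Pi_p:\R^m\to\cN_p$ the orthogonal projection. Let $E$ be the support of $H_f$. It has nonempty interior because $M$ is closed. From now on, constants may depend on $f$, but not on $k$ or on the unknowns.

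For a $C^1$-small section $u$ of $\cN$, let $X_u=f+u$, and let $J_u$ be the ratio of the volume elements of $X_u$ and $f$. Set
\[
\cE(u)=J_u\,\Pi H_{X_u}=H_f+\cL u+Q(u),
\]
where $\cL$ is the linearization at $u=0$. With the factor $J_u$ included, $\cE$ is the negative of the gradient of volume. In particular it has divergence form, and $\cL$ is the normal Laplacian plus a symmetric term of order zero.

\begin{lemma}
There is a smooth function $V$, supported in $E$, such that $\cL-V$ is invertible. Its inverse $G$ satisfies, for $\|u\|_{C^{1,\al}}$ small,
\[
\|GQ(u)\|_{C^{1,\al}}\le C\|u\|_{C^{1,\al}}^2,\qquad
\|GQ(u)\|_{C^{2,\al}}\le C\|u\|_{C^{1,\al}}\|u\|_{C^{2,\al}} .
\]
\label{le:G}
\end{lemma}

\pf Take $V_0\ge0$ supported in $E$ and not identically zero. By unique continuation \cite{Ar}, the form $\int V_0|\phi|^2$ is positive definite on the kernel of $\cL$. Hence $\cL-V$ is invertible when $V$ is a small positive multiple of $V_0$.

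We can write $Q(u)=\mbox{div}\,Q_1(p,u,\nabla u)+Q_0(p,u,\nabla u)$, where $Q_0$ and $Q_1$ are smooth and are $O(|u|^2+|\nabla u|^2)$. The first inequality is the Schauder estimate for equations in divergence form. The second is the usual Schauder estimate.
\fin

\noindent{\bf The points.} Given $k$, choose $k'=\lfloor k/2\rfloor$ points $p_1,\dots,p_{k'}$ of $E$ successively, each as far as possible from those before it. Let $100d$ be the distance from the last one to its predecessors. The $p_i$ are $100d$-separated, and every point of $E$ is within $100d$ of one of them. Comparing volumes gives
\[
C^{-1}k^{-1/n}\le d\le Ck^{-1/n}.
\]
Partition $E$ into measurable cells $\Omega_i$ by assigning each point to a nearest $p_i$.

In each ball $B(p_i,25d)$ choose two points, or three in one of the balls if $k$ is odd, at mutual distance at least $10d$. This gives $k$ points $x_j$. The balls $B(x_j,3d)$ are disjoint, and lie in $\omega$ for large $k$. Let $I_i$ be the set of indices of the points chosen near $p_i$.

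\medskip
\noindent{\bf The fluxes.} For small $\e>0$, the unknown will range over
\[
\cU=\{u\in C^{2,\al}(\cN):\ \|u\|_{C^{1,\al}}\le\e,\ \ \|u\|_{C^{2,\al}}\le d^{-2\al}\}.
\]
Choose a unit vector $\nu_i\in\cN_{p_i}$, and let $(b_j)_{j\in I_i}$ be $(1,-1)$ or $(1,1,-2)$. For $u\in\cU$ and $j\in I_i$, define
\begin{equation}
F_j=\Pi_{x_j}\Big(\Lambda b_jd^n\nu_i+\frac1{|I_i|}\int_{\Omega_i}(H_f+Vu)\Big).
\label{eq:flux}
\end{equation}
Here $\Lambda$ is a fixed constant, so large that the first term dominates the second. Then
\begin{equation}
C^{-1}d^n\le|F_j|\le Cd^n,\qquad \sum_{j\in I_i}F_j=\int_{\Omega_i}(H_f+Vu)+O(d^{n+1}).
\label{eq:bal}
\end{equation}
The second relation is our balancing condition. Apart from continuity in $u$, these are the only properties of the $F_j$ that we use. The terms containing $\Lambda$ cancel to leading order within each cell, and serve only to make all the necks comparable in size.

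\medskip
\noindent{\bf The ends.} The map $\Pi_{x_j}$ sends the normal space of $X_u$ at $x_j$ almost isometrically onto $\cN_{x_j}$. So there are a unique $\tau_j>0$ and a unique unit normal $e_j$ to $X_u$ at $x_j$ such that
\begin{equation}
-c_n\tau_j^{n-1}\,\Pi_{x_j}e_j=F_j .
\label{eq:tau}
\end{equation}
Use Euclidean coordinates centred at $X_u(x_j)$, in which the tangent plane is $\R^n$. Near $x_j$, $X_u$ is the graph of a function $h_j$ over $|x|\le2d$, and $\|h_j\|_{C^{2,\al}}\le C_1d^{-2\al}$. The rescaled function $\tau_j^{-1}h_j(\tau_jx)$ satisfies (\ref{eq:h}) with
\[
R=R_j=d/\tau_j,\qquad \kappa=\kappa_j=C_1\tau_jd^{-2\al}.
\]
By (\ref{eq:bal}) and (\ref{eq:tau}), $\tau_j^{n-1}$ is comparable to $d^n$. Hence $R_j$ is comparable to $d^{-1/(n-1)}$, and
\begin{equation}
\kappa_jR_j\le Cd^{1-2\al}\to0,\qquad
\kappa_jR_j^{\,n-1/2}\le Cd^{\frac1{2(n-1)}-2\al}\to0
\label{eq:small}
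\end{equation}
as $k\to\infty$. Proposition~\ref{pr:loc} therefore applies, with axis $e_j$ and $t=0$. Let $\hat Y_j$ and $\sigma_j$ be the resulting submanifold and source, dilated back to the original scale. Thus $\sigma_j(x)=\tau_j^{-1}\sigma(x/\tau_j)$. By equivariance, they do not depend on the choice of coordinates.

The approximate solution $\Sigma(u)$ is obtained from $X_u$ by replacing the graph of each $h_j$ with $\hat Y_j$. Each replacement exchanges a ball for a punctured ball, in a rotationally symmetric way. So $\Sigma(u)$ is a proper immersion of $M\setminus\{x_1,\dots,x_k\}$, and its compactification is $M$.

\section{Estimates on the error term}

We transfer the sources to $M$. Regard $\sigma_j(x)$ as a vertical vector at the point $(x,h_j(x))$ of $X_u$, and let $\sigma_j^\perp$ be its component normal to $X_u$. Set
\[
S_j=J_u\,\Pi\sigma_j^\perp .
\]
This is a section of $\cN$ supported in $B(x_j,3d)$. On the graph of $h_j$, the equation $\cE(u)=S_j$ is equivalent to $\cM(h_j)=\sigma_j$. By (\ref{eq:key}), $\Sigma(u)$ is minimal as soon as
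\begin{equation}
\cE(u)=\sum_jS_j .
\label{eq:outer}
\end{equation}
The error term for this equation is
\[
T(u)=\sum_jS_j-H_f-Vu .
\]
It is not small pointwise, but it is small in a weak sense.

\begin{lemma}
For $u\in\cU$ we have $\|T(u)\|_{C^{0,\al}}\le Cd^{-\al}$. Moreover,
\[
\sup_{u\in\cU}\|GT(u)\|_{C^{1,\al}}\longrightarrow0\quad\mbox{as }k\to\infty .
\]
\label{le:err}
\end{lemma}

\pf Since $\tau_j^{-1}R_j^{-n}=\tau_j^{n-1}d^{-n}$ is bounded, Lemma~\ref{le:sigma} and (\ref{eq:small}) give
\[
\sup|\sigma_j|+d^\al[\sigma_j]_\al\le C,\qquad \int\sigma_j\,dx=-c_n\tau_j^{n-1}e_j+o(d^n),
\]
uniformly in $j$ and $u$. The factors which convert $\sigma_j$ into $S_j$ involve only $u$ and $\nabla u$, so they are bounded in $C^{0,\al}$. The supports are disjoint. Hence $\sup|T(u)|\le C$, and the first assertion follows.

On the support of $\sigma_j$ we have $|\nabla h_j|\le Cd^{1-2\al}$ and $\Pi=\Pi_{x_j}+O(d)$. The factor $J_u$ converts the volume element of $M$ into that of the graph of $h_j$. So, by (\ref{eq:tau}),
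\[
\int_MS_j=\Pi_{x_j}\int\sigma_j\,dx+o(d^n)=F_j+o(d^n)
\]
as vectors of $\R^m$. Let $\phi$ be a smooth section of $\cN$. There are $O(d^{-n})$ cells, and $H_f+Vu$ vanishes outside their union. Therefore (\ref{eq:bal}) yields
\[
\int_M\langle T(u),\phi\rangle
=\sum_i\Big\langle\sum_{j\in I_i}F_j-\int_{\Omega_i}(H_f+Vu),\ \phi(p_i)\Big\rangle+o(1)=o(1),
\]
uniformly in $u$.

Consequently, for any choice of $u_k\in\cU$, the sequence $T(u_k)$ tends weakly to zero in $L^p$ for every finite $p$. For large $p$, the map $G:L^p\to W^{2,p}\subset C^{1,\al}$ is compact. This proves the second assertion.
\fin

\section{The nonlinear fixed point argument}

{\bf Proof of Theorem~\ref{th:2} :} Equation (\ref{eq:outer}) can be rewritten as
\[
u=\cT(u)\equiv G\big(T(u)-Q(u)\big).
\]
Fix $\e$ so small that $C\e\le1/4$ for the constant in Lemma~\ref{le:G}. By Lemmas~\ref{le:G} and \ref{le:err}, for all large $k$ and all $u\in\cU$,
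\begin{equation}
\|\cT(u)\|_{C^{1,\al}}\le o(1)+\frac\e4\le\frac\e2,\qquad
\|\cT(u)\|_{C^{2,\al}}\le Cd^{-\al}+\frac{d^{-2\al}}4\le\frac{d^{-2\al}}2 .
\label{eq:self}
\end{equation}
Thus $\cT$ maps $\cU$ into itself.

The set $\cU$ is convex, and compact in the $C^2$ topology. Suppose that $u$ converges in this topology, with $k$ fixed. Then $F_j$, $\tau_j$ and $e_j$ converge, and $h_j$ converges in $C^2$. By Proposition~\ref{pr:loc}, $S_j$ converges uniformly, and so does $Q(u)$. Hence $\cT(u)$ converges in $C^1$, and therefore in $C^2$ by (\ref{eq:self}). Schauder's theorem now provides a fixed point $u$, and $\Sigma(u)$ is minimal.

The $j$th end of $\Sigma(u)$ is the graph of
\[
\mbox{const}+\tau_j\psi(r/\tau_j)e_j+O(r^{1/2-n}),
\]
and this expansion may be differentiated twice. So the end is embedded and $|A|=O(r^{-n})$ on it. The total curvature is therefore finite.

A minimal submanifold of class $C^{2,\al}$ is smooth. After a change of parametrization inside $\omega$, we obtain a smooth immersion $X_k$. On a fixed neighbourhood of $M\setminus\omega$ we have $X_k=f+u$, where $\cE(u)=\cE(0)=0$ and $\|u\|_{C^{1,\al}}\le\e$. We may let $\e$ tend to zero slowly as $k\to\infty$. Elliptic regularity then gives the convergence of all derivatives.
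\fin

\noindent{\bf Proof of Theorem~\ref{th:1} :} If $M$ immerses in $\R^m$, apply Theorem~\ref{th:2} with $\omega=M$.

Conversely, let $\Sigma$ be a complete solution of (\ref{eq:ftc}). By Anderson's theorem each end is a graph over the exterior of a ball in an $n$-plane. Cutting off the graph function makes the end flat outside a larger ball. Replace this flat part by a rotationally symmetric cap in an $(n+1)$-dimensional affine subspace. The result is an immersion of the compactification.
\fin

\noindent{\bf Proof of Corollary~\ref{co:runge} :} Let $D$ be a compact subset of the interior of $\Sigma$. Extend the given section, normalized to unit length, to a normal field $\nu$ supported near $\partial\Sigma$. For small $\delta$, join $X$ to $X+\delta\nu$ along the boundary by half circles of diameter $\delta$, lying in the planes spanned by $\nu$ and the outward conormal. Smoothing the seams gives an immersion $f$ of the double $M$ of $\Sigma$, equal to $X$ near $D$. Now apply Theorem~\ref{th:2} with $\omega=M\setminus D$.
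\fin

\section{Embeddedness}

{\bf Proof of Theorem~\ref{th:3}(a) :} Here $E=M$, and $\Omega_i$ contains the open ball $B(p_i,50d)$. Since $H_f$ has a fixed sign and $\e$ is small, (\ref{eq:bal}) holds with $\Lambda=0$. With this choice $F_j$ points into $W$, so by (\ref{eq:tau}) the axis $e_j$ points out of $W$.

Span the waist of each $\hat Y_j$ by a nearly flat disc. The lower half of $\hat Y_j$, together with this disc, is a small bump on $X_u(M)$. The closed hypersurface with all these bumps still bounds an immersed copy of $W$. The upper half of $\hat Y_j$, together with the disc, bounds a region on the other side of the disc which is homeomorphic to a half-space. Gluing these regions to $W$ along the discs gives a properly immersed manifold with boundary $\Sigma(u)$.

For the last assertion, recall that a closed connected orientable $3$-manifold bounds a parallelizable $4$-manifold $W$ made of one $0$-handle and some $2$-handles \cite{Kp}. Such a $W$ immerses in $\R^4$ \cite{Hi2}. Lawson and Michelsohn \cite{LM} proved that a compact domain in a Riemannian manifold, built from handles of codimension at least two, is isotopic to one with strictly mean convex boundary. We apply this in an open collar extension of $W$, with the flat metric pulled back from $\R^4$.
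\fin

\noindent{\bf Proof of Theorem~\ref{th:3}(b) :} Let $f$ be an embedding of $M$ in $\R^{2n}$. We separate the sheets of $\Sigma(u)$ by harmonic functions with values in $\R^{2n+8}$. Choose unit vectors $a_1,\dots,a_k\in\R^{2n+8}$ at mutual distance at least $\delta_k=c\,k^{-1/(2n+7)}$. Since $n\ge3$, we can fix $\beta$ with
\begin{equation}
\frac{2n(n-1)}{2n+7}<\beta<n-2 .
\label{eq:beta}
\end{equation}

{\bf Step 1 : The perturbed equation.} Fix a large $k$. We enlarge the set of unknowns by $t=(t_0,t_1,\dots,t_k)$. Here $t_0\in C^{0,\al}(\cN)$, and for $j\ge1$, $t_j\in B_0$ vanishes where $\chi=1$. (We identify all the model catenoids with a fixed one, by frames which depend continuously on $u$.) Let $t$ range over a small closed ball, whose radius may depend on $k$. This ball is compact for locally uniform convergence. Using $t_j$ in Proposition~\ref{pr:loc}, we obtain an immersion $X$ depending continuously on $(u,t)$. Let $\gamma_0$ be its induced metric.

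On a manifold with asymptotically Euclidean ends and $0<\beta<n-2$, the Laplacian is an isomorphism between the H\"older spaces with decay $r^{-\beta}$ and $r^{-\beta-2}$. Hence, for small $\lambda>0$, the contraction mapping theorem gives a unique $\R^{2n+8}$-valued function $y$, close to the solution for $\lambda=0$, with
\[
\Delta_\gamma y=0,\qquad \gamma=\gamma_0+\lambda^2\langle dy,dy\rangle,\qquad
y=a_j+O(r^{-\beta})\ \mbox{ on the $j$th end}.
\]
It depends continuously on $(u,t)$, with bounds which are uniform on our compact set. Put
\[
\Theta=\mbox{tr}_{\gamma_0}A-\mbox{tr}_\gamma A .
\]
This normal field is $O(\lambda^2)$ in $C^{0,\al}$, and $O(\lambda^2r^{-n-2-2\beta})$ on the ends.

On $\hat Y_j$, rescaled as in \S4, let $\hat\Theta$ be the projection of $\Theta$ to $\cZ$ along the tangent plane. Set $t_j'=(1-\chi)\hat\Theta$. Let $\chi'$ be a cutoff function on the lower half, equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. Near $x_j$, define $t_0'$ from $\chi'\hat\Theta$ in the way that $S_j$ was defined from $\sigma$. Elsewhere set $t_0'=J_u\Pi\Theta$. The two definitions agree where both apply.

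By the room left in (\ref{eq:self}), the map
\[
(u,t)\longmapsto\big(G(T(u,t)+t_0-Q(u)),\ t'\big)
\]
sends our compact convex set to itself when $\lambda$ is small. Here $T(u,t)$ is the error term of \S6, for which Lemma~\ref{le:err} holds unchanged. The map is continuous, so it has a fixed point. At this fixed point $\cM(h)=\sigma+\chi'\hat\Theta$ near each $x_j$. Together with (\ref{eq:loc}) and (\ref{eq:sigma}), this gives $H_X=\Theta$ everywhere, that is, $\mbox{tr}_\gamma A=0$.

It follows that $\Delta_\gamma X$ is tangent to $X$. On the other hand, $\gamma$ is the metric induced by $\tilde X=(X,\lambda y)$. Its mean curvature vector is $(\Delta_\gamma X,0)$, and this is normal to $\tilde X$. Hence $\Delta_\gamma X=0$. Thus $\tilde X$ is a proper minimal immersion into $\R^{4n+8}$. The decay of $y$ shows that it has finite total curvature, and its compactification is $M$.

\medskip
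{\bf Step 2 : The double points of $X$.} We use the rescaled variable $r$ on each $\hat Y_j$. Let $D_j$ be the part of $\hat Y_j$ parametrized by $K_{R_j/2}$. After rescaling, $D_j$ is $C^1$-close to a translate of the catenoid. Its $C^0$ distance from that translate is at most
\[
C\kappa_jR_j^2\le Cd^{\,2-2\al-\frac n{n-1}},
\]
which tends to zero because $n\ge3$. So $D_j$ is embedded.

Call the part $r\ge R_j/4$ of the upper half the {\it far part} of $D_j$, and the part $r\le R_j/4$ of both halves its {\it core}. What remains of the whole submanifold after removing all far parts and cores is $C^1$-close to $f$, hence is embedded. The core of $D_j$ lies in the ball of radius $d/3$ about $X_u(x_j)$. Outside the far parts, only points of $D_j$ are mapped into this ball.

Therefore, if $p\ne p'$ and $X(p)=X(p')$, then after exchanging them if necessary, $p$ lies in the far part of some $D_j$ and $p'\notin D_j$.

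\medskip
{\bf Step 3 : Separation.} Let $v$ be the bounded $\gamma$-harmonic function which tends to $0$ on the $j$th end and to $1$ on the others. Comparing limits on the ends, the maximum principle gives
\begin{equation}
\frac{\delta_k^2}2\,v\le1-\langle a_j,y\rangle\le2v .
\label{eq:v}
\end{equation}
Let $\mu>0$ be the minimum of $v$ on $\partial D_j$. Then $v\ge\mu$ outside $D_j$. Harnack's inequality on the annulus $R_j/4<r<R_j$ of the lower half gives $v\le C\mu$ on $\partial D_j$, and hence on $D_j$. Here $C$ is independent of $k$, provided that $\lambda$ is small enough.

Since $\beta<n-2$, the function $r^{-\beta}$ is superharmonic on the upper half for $r\ge r_0$, with $r_0$ independent of $k$. So $v\le C\mu r^{-\beta}$ there. By (\ref{eq:v}),
\[
1-\langle a_j,y(p)\rangle\le C\mu R_j^{-\beta},\qquad
1-\langle a_j,y(p')\rangle\ge\frac{\mu\,\delta_k^2}2 .
\]
Finally, $R_j$ is comparable to $k^{1/(n(n-1))}$, so (\ref{eq:beta}) gives $R_j^{-\beta}=o(\delta_k^2)$. Thus $y(p)\ne y(p')$ when $k$ is large. The proper immersion $\tilde X$ is injective, and is therefore an embedding.
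\fin

\end{document}
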